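\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On primitive generalised hexagons and octagons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove that a finite thick generalised hexagon or octagon is classical if it admits a group of automorphisms acting primitively on both points and lines. Flag-transitivity is not assumed.
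\end{abstract}

A \emph{generalised $m$-gon} is a point-line geometry whose incidence graph has diameter $m$ and girth $2m$. It is \emph{thick} if every vertex of this graph has valency at least three. Feit and Higman \cite{FH} showed that a finite thick generalised $m$-gon with $m\ge 3$ has $m\in\{3,4,6,8\}$. The only known finite thick generalised hexagons and octagons are those of the groups $G_2(q)$, ${}^3D_4(q)$ and ${}^2F_4(q)$ and their duals, and we call these \emph{classical}. Each of them has a group of automorphisms that is primitive on points, primitive on lines and transitive on flags. It is a long-standing problem to decide whether these properties characterise them.

The corresponding problem for projective planes was studied by Kantor \cite{Ka}. For generalised quadrangles it was recently solved by Burness, Feng and Lu \cite{BFL}, assuming all three properties. For hexagons and octagons, Buekenhout and Van Maldeghem \cite{BvM} classified the distance-transitive examples. Schneider and Van Maldeghem \cite{SvM} then showed that a group with the three properties is almost simple of Lie type, and Bamberg, Glasby, Popiel, Praeger and Schneider \cite{BGPPS} obtained the same conclusion from point-primitivity alone. Morgan and Popiel \cite{MP} have since dealt with the Suzuki and Ree groups, and Glasby, Pierro and Praeger \cite{GPP} have excluded the reducible and imprimitive point-stabilisers in groups with socle $\PSL_d(q)$. To our knowledge the problem has remained open for the other groups of Lie type, even with flag-transitivity.

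Our approach resembles the work of Giudici and King \cite{GK} on edge-primitive $3$-arc-transitive graphs, a class that contains the incidence graphs of some classical polygons. They replace the graph by a small configuration of subgroups, one of them maximal, and then run through the types of maximal subgroup, discarding most of them by arithmetic tests. We do the same with the stabilisers of a point and a line. Our first result solves the problem, and it does not need flag-transitivity.

\begin{bigthm}\label{thm:main}
Let $\Gamma$ be a finite thick generalised hexagon or octagon. Suppose that some $G\le\Aut(\Gamma)$ is primitive on the points and primitive on the lines of $\Gamma$. Then, up to duality, $\Gamma$ is one of the classical polygons in Table~\ref{tab:main}.
\end{bigthm}

\begin{table}[!h]
\caption{The polygons in Theorem \ref{thm:main}}
\label{tab:main}
\centering
\begin{tabular}{c c c c}
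$\Gamma$ & Order $(s,t)$ & Associated group & Conditions\\ \hline \\[-2.5ex]
split Cayley hexagon & $(q,q)$ & $G_2(q)$ & \\
twisted triality hexagon & $(q^3,q)$ & ${}^3D_4(q)$ & \\
Ree--Tits octagon & $(q,q^2)$ & ${}^2F_4(q)$ & $q=2^{2a+1}$\\ \hline
\end{tabular}
\end{table}

Our main arithmetic test is the power of the defining characteristic that divides the number of points. We write $n_p$ for the largest power of the prime $p$ dividing $n$. Our second result shows that this power is large in every non-parabolic primitive action.

\begin{bigthm}\label{thm:index}
Let $G$ be a primitive group of degree $n\ge 364$ whose socle $T$ is a simple group of Lie type in characteristic $p$, other than a Suzuki or Ree group. If the point-stabiliser in $T$ is not parabolic, then $n<\frac54 n_p^3$.
\end{bigthm}

\begin{rem}
The idea of bounding the prime powers that divide the number of points is not new. Kantor \cite{Ka} uses it for planes, together with the Diophantine result of Nagell and Ljunggren that we need in Lemma~\ref{lem:kappa}. Inequalities similar to Lemma~\ref{lem:arith}(i) for $p=2,3$ are used in \cite{MP}.
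\end{rem}

\begin{rem}
Both theorems depend on the classification of finite simple groups. The information that we need from the published lists of maximal subgroups is mostly collected in Lemmas~\ref{lem:R} and~\ref{lem:E}. No machine computation is required. We do not settle the case where $G$ is assumed only to be point-primitive.
\end{rem}

The paper is arranged as follows. Section~\ref{sec:prelim} contains the facts that we need about polygons and maximal subgroups, and describes the method. Section~\ref{sec:parabolic} treats parabolic stabilisers. In Section~\ref{sec:index} we prove Theorem~\ref{thm:index}, which disposes of the remaining octagons and most hexagons. Section~\ref{sec:hex} deals with the hexagons that are left and ends with the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Given a prime $p$, put $\eps(n)=n/n_p^2$ for a positive integer $n$, and $\eps(X)=\eps(|X|)$ for a finite group $X$. The function $\eps$ is multiplicative.

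Throughout, $\Gamma$ is a finite thick generalised $m$-gon with $m\in\{6,8\}$. It has $v$ points and $b$ lines, with $s+1$ points on each line and $t+1$ lines through each point. Distances are measured in the incidence graph. By \cite[Sections 1.5 and 1.7]{vM} we have $v=(s+1)M$ and $b=(t+1)M$, where $M$ is as follows.
\begin{itemize}
\item If $m=6$, then $st=u^2$ for an integer $u$, $t\le s^3$, $s\le t^3$ and
\[ M=1+st+s^2t^2=(u^2+u+1)(u^2-u+1).\]
\item If $m=8$, then $2st=z^2$ for an integer $z$, $t\le s^2$, $s\le t^2$ and
\[ M=(1+st)(1+s^2t^2)=(st+1)(st+z+1)(st-z+1).\]
\end{itemize}
In each case the factors in the last product are odd and pairwise coprime. If $m=6$, then $9\nmid M$ and every prime divisor of $M$ other than $3$ is congruent to $1$ modulo $3$.

\begin{lem}\label{lem:arith}
Let $p$ be a prime, and suppose that $s,t\ge3$ if $m=6$. After replacing $\Gamma$ by its dual if necessary, one of the following holds:
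\begin{enumerate}[(i)]
\item $v>\frac54v_p^3$;
\item $m=6$, $p\equiv1\pmod 3$, $p\mid M$ and $p\nmid s+1$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $m=6$. Suppose that $p\mid M$ and $p\ne3$. If $p$ divided both $s+1$ and $t+1$, then $M\equiv3\pmod p$, a contradiction. So (ii) holds for $\Gamma$ or its dual.

Otherwise we arrange that $s\le t$, so that $v\ge(s+1)(s^4+s^2+1)>(s+1)^4$. If $p\nmid M$, then $v_p\le s+1$ and (i) holds. If $p=3$, then $v_3\le3(s+1)_3$. For $s\ge8$ we have $v>50(s+1)^3$, for $s=5$ we have $v_3\le 9$ and $v>6^4$, and for the other values of $s$ we have $v_3\le3$. Thus (i) holds again.

Now let $m=8$. If $p\nmid M$, then $v_p\le s+1$ and $v>8s^3(s+1)$, giving (i). Suppose that $p\mid M$. Then $p$ is odd, and it does not divide both $s+1$ and $t+1$, as otherwise $M\equiv4\pmod p$. We arrange that $p\nmid s+1$, and that $s\ge t$ if also $p\nmid t+1$. Then $v_p\le st+z+1$, so
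\[ \frac{v}{v_p^3}\ge (s+1)\,\frac{(st+1)(st-z+1)}{(st+z+1)^2}.\]
The fraction increases with $z$, and equals $45/169$ for $z=4$ and $247/625$ for $z=6$. This gives (i) if $s\ge4$, and also if $s=3$, since then $t=6$. If $s=2$, then $t=4$, so $p=5$ by our choice of $\Gamma$, and $v=1755$ has $v_5=5$.
\end{proof}

Let $X$ be a group of automorphisms of a hexagon. If two fixed elements are at distance less than $6$, then the unique shortest path between them is fixed. Consequently, if $X$ fixes a point and a line, then its fixed elements form a connected subgraph of diameter at most $6$. If this subgraph has no vertex of valency one, then it is a generalised hexagon, not necessarily thick, and we call it a \emph{subhexagon}. A subhexagon with constant valencies $s'+1$ on lines and $t'+1$ on points has $(s'+1)(1+s't'+s'^2t'^2)$ points.

\begin{lem}\label{lem:fix}
Suppose that Lemma \ref{lem:arith}(ii) holds. Let $V\ne1$ be a $p$-group of automorphisms of $\Gamma$ fixing exactly $f>0$ points.
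\begin{enumerate}[(a)]
\item If $V$ fixes a line, then its fixed elements form a subhexagon, and the number of fixed points on each fixed line is congruent to $s+1$ modulo $p$.
\item If $p\mid t+1$, then $f\le v/(u^2-u+1)$. If in addition $V$ fixes a line, then $f>f_p^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The number of fixed neighbours of a fixed element is congruent to $s+1$ or $t+1$ modulo $p$. It is never $1$, because $p\mid M$ implies $p\nmid st$.

(b) If $V$ fixes no line, then its fixed points are pairwise at distance $6$. So $f(1+s+st)\le v$, which suffices.

Suppose that $V$ fixes a line. As $t\equiv-1$, we have $s^2-s+1\equiv0\pmod p$, so $s+1\not\equiv0,1,2\pmod p$. Hence the subhexagon in (a) is thick, of order $(s',t')$ say, with $t'\ge6$. Thas \cite{Th} showed that a proper subhexagon satisfies $s'^2t'^2\le st$. Thus $f\le(s+1)(u^2+u+1)=v/(u^2-u+1)$. Finally write $s't'=u'^2$, where $u'\ge3$. Since $p\nmid s'+1$, we have $f_p\le u'^2+u'+1$, and so $f\ge3\cdot\frac7{13}f_p^2$.
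\end{proof}

We now turn to groups. Until the proof of Theorem~\ref{thm:main}, $T$ is a simple group of Lie type over $\mathbb F_q$ in characteristic $p$, and is not a Suzuki or Ree group. We regard $\Sp_4(2)'$ and $G_2(2)'$ as $\PSL_2(9)$ and $\PSU_3(3)$. Then $T=O^{p'}(\bT_\sigma)$, where $\bT$ is a simple algebraic group of adjoint type and $\sigma$ is a Frobenius endomorphism. Let $l$ be the rank of $\bT$ and $N$ its number of positive roots, so that $|T|_p=q^N$.

Let $\bY$ be a $\sigma$-stable connected reductive subgroup of rank $l_Y$, and let $e_i$ be the degrees of its Weyl group. The order formula \cite[Section 2.9]{Ca} gives
\begin{equation}\label{eq:order}
\eps(\bY_\sigma)=q^{l_Y}\prod_{i=1}^{l_Y}|1-\zeta_iq^{-e_i}|
\end{equation}
for certain roots of unity $\zeta_i$. Thus $\eps(\bY_\sigma)\ge(q-1)^{l_Y}$, and $\eps(\bY_\sigma)\ge(q-q^{-1})^{l_Y}$ if $\bY$ is semisimple. The formula also gives $\eps(T)\le\eps(\bT_\sigma)<q^l$.

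Let $G$ be a primitive group of degree $n$ with socle $T$, and let $H$ be a point-stabiliser in $T$. Suppose that $H$ is not parabolic. Then $O_p(H)=1$ by the Borel--Tits theorem. We divide the possibilities for $H$ into three types.
\begin{enumerate}
\item[(R)] $H=T\cap\bX_\sigma$, where $\bX$ is a $\sigma$-stable closed subgroup and $\bX^\circ$ is reductive of positive dimension.
\item[(F)] $H=T\cap\bT_{\sigma_0}$, where $\sigma_0$ is a Frobenius endomorphism with $\sigma_0^k=\sigma$ and $k\ge2$. Here we write $q=q_0^k$ and $Q=q/q_0$.
\item[(E)] Everything else.
\end{enumerate}
If $T$ is classical, we write $d$ for the dimension of its natural module. When $d\ge16$ we place all members of Aschbacher's class $\mathcal S$ of almost simple irreducible subgroups in type (E). With this convention the subgroups of type (R) are explicitly known. They are described in \cite[Chapter 4]{KL}, \cite[Chapter 8]{BHRD} and \cite{Sc} for classical groups, and in \cite{LSS}, \cite[Theorem 8]{LSe} and \cite{CST} for exceptional groups.

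For $H$ of type (R), let $\bX^\circ$ have rank $l_X$ and $N_X$ positive roots, and put
\[ c=l-l_X,\qquad \delta=N-N_X,\qquad w=|\bX_\sigma:\bX^\circ_\sigma|.\]
Since $n$ is obtained from $|\bT_\sigma:\bX_\sigma|$ by dividing by an integer prime to $p$, we have
\begin{equation}\label{eq:R}
n_p=q^\delta/w_p\quad\text{and}\quad \eps(n)<q^lw_p/\eps(\bX^\circ_\sigma).
\end{equation}
Similarly, for $H$ of type (F) we have
\begin{equation}\label{eq:F}
n_p=Q^N\quad\text{and}\quad \eps(n)<Q^l\prod_{i=1}^l(1-q_0^{-e_i})^{-1}.
\end{equation}

\begin{lem}\label{lem:R}
Let $H$ be of type {\rm(R)}.
\begin{enumerate}[(a)]
\item We have $w_p^2\le q^{\delta-l}$, unless one of the following holds:
\begin{enumerate}[(i)]
\item $(\bT,\bX^\circ)=(D_l,B_{l-1})$ with $l\ge3$, where $D_3=A_3$;
\item $p=2$ and $(\bT,\bX^\circ)=(C_l,D_l)$ with $l\ge1$, up to graph automorphisms;
\item $T$ is $\PSL_3(2)$, $\PSL_3(3)$, $\PSU_3(3)$, $\PSL_4(2)$ or $\PSU_4(2)$, or else $\bX^\circ$ is a torus and $T$ is $\Sp_4(4)$ or $\Omega_8^+(2)$.
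\end{enumerate}
\item If $p\ge7$ and $c>0$, then $\bX^\circ$ is semisimple, and either $(\bT,\bX^\circ)$ is in Table~\ref{tab:R} or
$q^{\delta-4c}\ge\frac1{512}(49/48)^{4l_X}w_p^5$.
\end{enumerate}
\end{lem}

\begin{table}[!h]
\caption{The pairs in Lemma \ref{lem:R}(b)}
\label{tab:R}
\centering
\begin{tabular}{c c c c}
Row & $(\bT,\bX^\circ)$ & $c$ & $n^*=|\bT_\sigma:\bX^\circ_\sigma|$\\ \hline \\[-2.5ex]
1 & $(A_2,A_1)$, $(A_3,C_2)$ & $1$ & $q^2(q^3\pm1)$\\
2 & $(C_2,A_1)$, $(B_3,G_2)$, $(D_4,B_3)$ & $1$ & $q^3(q^4\pm1)$\\
3 & $(A_4,B_2)$, $(A_5,C_3)$ & $2$ & $q^6(q^3\pm1)(q^5\pm1)$\\
4 & $(D_4,G_2)$ & $2$ & $q^6(q^4-1)^2$ or $q^6(q^8+q^4+1)$\\ \hline
\end{tabular}
\end{table}

\begin{proof}
We read off $\bX$ from the lists cited above.

(a) Outside case (i) we have $\delta\ge l$, so we may assume that $p\mid w$. Suppose first that $\bX$ permutes $k$ subspaces of dimension $a$ whose direct sum is the natural module of $\bT$. This includes the field extension subgroups. In type $A$ we have $w\mid k!$ and $\delta-l=a^2\binom k2-ak+1$. In the other types, if the subspaces are non-degenerate and $a$ is even, then $\delta-l=\frac12(a^2\binom k2-ak)$. Here $w$ divides $k!$ in the symplectic case and $2^{k-1}k!$ in the orthogonal case. These formulae give the exceptions in (ii) with $l\le2$, and those in (iii) other than $\Sp_4(4)$.

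The orthogonal subgroups of symplectic groups give (ii). The torus normalisers in $\Sp_4(q)$ have $w\le8$ and $\delta=4$, and give $\Sp_4(4)$. In an orthogonal group, the stabiliser of a non-degenerate subspace or of a pair of totally singular subspaces has $w=2$ and $\delta\ge l+2$ whenever $p\mid w$. The subgroup $A_2$ of $G_2$ has $w=2$, $\delta=3$ and $q\ge4$. All other listed subgroups with $p\mid w$ satisfy $w_p^2\le p^{\delta-l}$.

(b) The listed subgroups with $c>0$ have $\bX^\circ$ semisimple. We have $\delta-4c=(N-4l)-(N_X-4l_X)$. For
\[ C_a<A_{2a-1},\qquad B_a<A_{2a},\qquad D_a<A_{2a-1},\qquad B_aB_{a'}<D_{a+a'+1}\]
this equals $(a-1)(a-4)$, $a(a-3)$, $(a-2)^2$ and $2aa'+a+a'-4$ respectively. For the other subgroups it is negative only for $A_1<C_2$, $G_2<B_3$, $G_2<D_4$ and the triality images of $B_3<D_4$. Thus Table~\ref{tab:R} lists the pairs with $\delta<4c$.

Suppose that $\delta\ge4c$. If $p\nmid w$ and $l\le75$, then the right side of the required inequality is less than $1$. In general it is at most $q^{l/20}w_p^5$. If $p\nmid w$ and $l>75$, then $\delta-4c\ge l-5$. If $p\mid w$, then $\bX$ permutes at least seven factors, $\delta-4c\ge l$ and $w_p\le q^{l/6}$. The inequality follows in each case.
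\end{proof}

We need two results of Zenkov \cite{Ze}. In any finite group $X$ there are three Sylow $p$-subgroups whose intersection is $O_p(X)$. If $X$ is almost simple and $p\ge5$, then there are two that intersect trivially. Hence
\begin{equation}\label{eq:zenkov}
|X|_p^3\le|X|^2\ \text{ if } O_p(X)=1,\qquad |X|_p^2\le|X|\ \text{ if $X$ is almost simple and $p\ge5$.}
\end{equation}

\begin{lem}\label{lem:E}
Let $H$ be of type {\rm(E)}, with $n\ge364$.
\begin{enumerate}[(a)]
\item Either $|H|\le q^{N-l}$, or both $|H|_p^2\le|H|$ and $|H|_p\le q^{N-l}$.
\item Suppose that $p\equiv1\pmod3$. Then $|H|_p^2\le|H|$. If $N\ge4l$, then $|H|_p\le q^{N-4l}$ or $|H|_p\le p^2$. If $N<4l$, then either $p\nmid|H|$, or $|H|_p=7$ and $|H|\ge168$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $T$ is classical with $d\le15$, or is $G_2(q)$ or ${}^3D_4(q)$. This covers all cases with $N<4l$. The subgroups are listed in \cite[Chapter 8]{BHRD} and \cite{Sc}. Those of type (E) all satisfy $|H|_p^2\le|H|$. They satisfy $|H|_p\le q^{N-l}$ except for $\mathrm A_5<\PSL_2(9)$ and $\mathrm A_6<\PSL_3(4)$, which have index $6$ and $56$. If $p\equiv1\pmod3$, then $|H|_p\le p^2$, and when $N<4l$ the only such prime $p$ that can divide $|H|$ is $7$, to the first power. In that case $|H|\ge168$.

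Next let $T$ be classical with $d\ge16$. Then $N-l\ge3d$ and $N-4l\ge3d/2$, and both bounds can be doubled in type $A$. The subgroups of type $\mathrm O_1\wr\mathrm S_d$, and the alternating and symmetric groups on the fully deleted permutation module, satisfy $|H|_p^2\le|H|$ and $|H|_p\le q^{d+1}$. Every other subgroup of type (E) is an extraspecial normaliser or lies in $\mathcal S$. It has order less than $q^{3d}$, or $q^{6d}$ if $T$ is unitary. This is immediate for extraspecial normalisers and is Liebeck's theorem \cite[Theorem 5.2.4]{KL} for $\mathcal S$. So (a) holds. Part (b) follows from \eqref{eq:zenkov}, applied for an extraspecial normaliser to its nonabelian composition factor.

Finally let $\bT$ be $F_4$, $E_6$, $E_7$ or $E_8$. If $|H|^3<|T|$, then $|H|<q^{(2N+l)/3}\le q^{N-l}$. Otherwise $H$ is listed in \cite{AB}, and is either ${}^2F_4(q)<F_4(q)$ or one of finitely many groups with $q\le3$. These satisfy the second alternative in (a).

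Now let $p\equiv1\pmod3$. By \cite[Theorem 8]{LSe}, $H$ is almost simple or one of finitely many explicit groups, and $|H|_p^2\le|H|$ in either case. For $E_7$ and $E_8$ we have just seen that $|H|^3<|T|$. For $F_4$ and $E_6$ the lists in \cite{Cr} give $|H|<q^{16}$. Hence $|H|_p\le q^{N-4l}$.
\end{proof}

We can now describe the proof of Theorem~\ref{thm:main}. By \cite{BGPPS} the group $G$ is almost simple of Lie type, and its socle is transitive on points and on lines. We study the stabilisers $H$ and $K$ in the socle of a point and a line. If one of them is parabolic, then the absence of short cycles in $\Gamma$ forces $\Gamma$ to be the building. Otherwise Theorem~\ref{thm:index} contradicts Lemma~\ref{lem:arith}(i). This leaves Lemma~\ref{lem:arith}(ii), where we eliminate the types (R), (F) and (E) in turn.

\section{Parabolic stabilisers}\label{sec:parabolic}

In this section we prove the following.

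\begin{prop}\label{prop:parabolic}
Suppose that $T\le\Aut(\Gamma)$ is transitive on points and on lines, and that the stabiliser of a point is parabolic. Then $T$ is $G_2(q)$ or ${}^3D_4(q)$, and $\Gamma$ is the associated hexagon or its dual.
\end{prop}

Let $B$ be a Borel subgroup of $T$. Let $W=\langle r_i\mid i\in I\rangle$ be the Weyl group of the corresponding $BN$-pair, and for $J\subseteq I$ let $P_J\ge B$ be the standard parabolic subgroup of type $J$. We abbreviate $P_{\{i\}}$ to $P_i$.

\begin{lem}\label{lem:panel}
Suppose that $T$ is transitive on points and that a point $\alpha$ has stabiliser $P_J$. Then there is $i\in I\setminus J$ such that the $P_i$-orbit of $\alpha$ is contained in a line.
\end{lem}

\begin{proof}
Identify the points with the $J$-residues of the building of $T$. The group $T$ is transitive on the ordered pairs of chambers at any given Weyl distance. Choose $\omega\in W$ of least length such that chambers at distance $\omega$ lie in distinct collinear points. Then $\omega$ is the shortest element of $W_J\omega W_J$.

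Suppose that $\omega$ has length at least two, and write $\omega=r_j\omega'r_i$ with the lengths adding. Then $i,j\notin J$. Take chambers $x_0,y_0$ at distance $\omega'$. The building is thick, so there are two further chambers $x,x'$ in the $j$-panel of $x_0$ and two further chambers $y,y'$ in the $i$-panel of $y_0$. Each of $x,x'$ is at distance $\omega$ from each of $y,y'$. Thus the two distinct points containing $x$ and $x'$ are both collinear with two other points. Since $\Gamma$ has no quadrangles, these two points are collinear. But $x$ and $x'$ are at distance $r_j$, contradicting the choice of $\omega$.

Hence $\omega=r_i$ for some $i\notin J$, and the points in the $P_i$-orbit of $\alpha$ are pairwise collinear. As $\Gamma$ has no triangles, they lie on a line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parabolic}]
Let $T_\alpha=P_J$, and let $i$ and the line $L$ be given by Lemma~\ref{lem:panel}. Then $P_i$ fixes $L$, so $T_L=P_{J'}$ with $i\in J'\setminus J$. By the dual of the lemma there is $j\notin J'$ such that the lines in the $P_j$-orbit of $L$ pass through a common point. This point is fixed by $P_j$, and it must be $\alpha$ because $B$ fixes only one point. So $j\in J\setminus J'$.

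Now $P_{\{i,j\}}\cap P_J=P_j$ and $P_{\{i,j\}}\cap P_{J'}=P_i$. Therefore the images of the flag $(\alpha,L)$ under $P_{\{i,j\}}$ form a generalised $m'$-gon inside $\Gamma$, where $m'$ is the order of $r_ir_j$. Comparing girths gives $m'\ge m\ge6$. It follows that $I=\{i,j\}$, that $m'=m=6$, and that $T$ is $G_2(q)$ or ${}^3D_4(q)$. The hexagon of $T$ is then a spanning subgraph of the incidence graph of $\Gamma$. Any further edge would create a cycle of length at most $6$, so the two graphs are equal.
\end{proof}

\section{Non-parabolic stabilisers}\label{sec:index}

We now prove Theorem~\ref{thm:index} in a slightly stronger form.

\begin{prop}\label{prop:index}
Let $G$ be a primitive group of degree $n\ge364$ with socle $T$, and suppose that the point-stabiliser $H$ in $T$ is not parabolic. Then $n<\frac54n_p^3$. Moreover, if $l\ge2$ then $n_p\ge p^2$.
\end{prop}

\begin{proof}
The first assertion is equivalent to $\eps(n)<\frac54n_p$. In each case below the second assertion is visible from the value of $n_p$.

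Let $H$ be of type (R). If $w_p^2\le q^{\delta-l}$, then \eqref{eq:R} gives $\eps(n)<q^lw_p\le n_p$. Otherwise we are in one of the cases of Lemma~\ref{lem:R}(a). In case (i) we have $n_p=q^{l-1}$ and $n\le q^{l-1}(q^l+1)<n_p^3$. In case (ii) we have $n=\frac12q^l(q^l\pm1)$ with $q^l\ge32$, and $n_2=\frac12q^l$, so $n<n_2^3$. In case (iii), the first five groups have no primitive action of degree at least $364$ by \cite{Atlas}. For the last two, $(n,n_2)$ is $(4896,32)$, $(13600,32)$ or $(11200,64)$.

Next let $H$ be of type (F). If $l\ge2$, then $\prod_i(1-q_0^{-e_i})>\frac12$ and $N>l$. So \eqref{eq:F} gives $\eps(n)<2Q^l\le Q^N=n_p$. If $l=1$, then $q_0\ge3$, since $\PSL_2(2)$ gives a primitive action only when $q=4$. Hence $\eps(n)<\frac98Q=\frac98n_p$.

Finally let $H$ be of type (E). By Lemma~\ref{lem:E}(a) and \eqref{eq:zenkov} we have $|H|_p^3/|H|\le q^{N-l}$, and also $n_p\ge q^l$. As $|T|=\eps(T)q^{2N}<q^{2N+l}$, we get
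\[ \frac n{n_p^3}=\frac{|T|}{q^{3N}}\cdot\frac{|H|_p^3}{|H|}<1.\qedhere\]
\end{proof}

\section{Hexagons: the remaining case}\label{sec:hex}

We work under the following assumptions.

\begin{hyp}\label{hyp}
The polygon $\Gamma$ is a hexagon with $s,t\ge3$. The group $G\le\Aut(\Gamma)$ has socle $T$ and is primitive on points and on lines. The stabilisers $H$ and $K$ in $T$ of a point and a line are not parabolic. Finally, $p\equiv1\pmod3$, $p\mid M$ and $p\nmid s+1$.
\end{hyp}

The aim of this section is the next result, which we prove by considering each type of subgroup $H$.

\begin{prop}\label{prop:hex}
Hypothesis \ref{hyp} never holds.
\end{prop}

Assume Hypothesis~\ref{hyp} from now on. Then $p\ge7$ and $v,b\ge364$. Write $M=\mu\mu'$, where $\{\mu,\mu'\}=\{u^2+u+1,u^2-u+1\}$ and $p\mid\mu$. Then $\mu=\kappa v_p$, where $\kappa$ is prime to $10p$. Since $u\ge3$, we have
\begin{equation}\label{eq:eps}
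\eps(v)=(s+1)\kappa^2\mu'/\mu\ge\tfrac7{13}(s+1)\kappa^2 .
\end{equation}

\begin{lem}\label{lem:kappa}
Suppose that $v_p>p$, which holds whenever $l\ge2$. Then $\kappa\ge3$, and
\begin{enumerate}[(a)]
\item $s+1<\frac29\eps(v)$;
\item $v_p<\frac1{512}\eps(v)^4$;
\item $v_p<\frac1{32}\eps(v)^2|H|/|K|$.
\end{enumerate}
\end{lem}

\begin{proof}
If $l\ge2$, then $v_p>p$ by Proposition~\ref{prop:index}. Suppose that $\kappa=1$. By a theorem of Nagell and Ljunggren \cite{Lj}, the only solution of $x^2+x+1=y^a$ in positive integers with $a\ge2$ is $18^2+18+1=7^3$. So $p=7$ and $u\in\{18,19\}$. Then $v<7^9$, and $v$ is divisible by $307$ or $127$.

Every proper subgroup of $T$ has index at least $q^l$, so $q^l\le7^8$. Each prime divisor of $|T|$ other than $7$ divides $q^i-1$ for some $i\le4l$, and so $7$ has order at most $32$ modulo that prime. However, $7$ has order $153$ modulo $307$ and order $126$ modulo $127$. Therefore $\kappa\ge3$.

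Part (a) now follows from \eqref{eq:eps}, and in particular $s+1<\eps(v)/4$. From $t\le s^3$ we get $v<(s+1)^9$. From $(t+1)/(s+1)=b/v=|H|/|K|$ we get
\[ v<(s+1)^3(t+1)^2=(s+1)^5|H|^2/|K|^2 .\]
Substituting $v=\eps(v)v_p^2$ in these two inequalities gives (b) and (c).
\end{proof}

\subsection{Reductive subgroups}

\begin{lem}\label{lem:notR}
The subgroup $H$ is not of type {\rm(R)}.
\end{lem}

\begin{proof}
Suppose otherwise. If $l=1$, then $H$ is dihedral and $\eps(v)=(q\pm1)/2q<1$, contrary to \eqref{eq:eps}. So $l\ge2$ and Lemma~\ref{lem:kappa} applies.

First suppose that $c=0$. Then $w$ divides the order of the Weyl group of $\bT$, so $w_p\le q^{l/6}$. Also $w_p^2\le q^{\delta-l}$ by Lemma~\ref{lem:R}(a), and $\eps(v)<(7/6)^lw_p$ by \eqref{eq:R}. As $(7/6)^4<7^{1/3}$, Lemma~\ref{lem:kappa}(b) gives
\[ q^\delta<q^{l/3}w_p^5\le q^{l/3+l/2+\delta-l},\]
which is absurd.

So $c>0$ and $\bX^\circ$ is semisimple. Now \eqref{eq:R} gives $\eps(v)<q^c(49/48)^{l_X}w_p$. By Lemmas~\ref{lem:kappa}(b) and~\ref{lem:R}(b), the pair $(\bT,\bX^\circ)$ is in Table~\ref{tab:R}. Thus $v=n^*/j$ for an integer $j$ prime to $p$. By \eqref{eq:eps}, the number
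\[ J=\eps(n^*)\,\mu/\mu'=j(s+1)\kappa^2 \]
is an integer prime to $p$. We show that it is very close to $q^c$.

Put $\eta=2/(\sqrt{\kappa v_p}-2)$, and note that $\eta<\frac15$ since $\kappa v_p\ge147$. We have $|\mu/\mu'-1|=2u/\mu'<2/(u-1)<\eta$. Hence
\[ |J-q^c|\le q^c\eta+\tfrac65\,|\eps(n^*)-q^c| .\]
The quantity $|\eps(n^*)-q^c|$ is at most $q^{-2}$ in rows 1 and 2, and at most $2/q$ in rows 3 and 4. The term $q^c\eta$ is less than $0.47$ in row 2 and less than $0.17$ in rows 3 and 4. In row 1 it is less than $0.85$ if $\kappa\ge7$, and less than $1.39$ if $\kappa=3$.

Since $J\ne q^c$, we must be in row 1 with $\kappa=3$ and $J=q\pm1$. As $9\mid J$ and $q\equiv1\pmod3$, we have $J=q-1$. The definition of $J$ now reads $(q-1)\mu'=3(q^3\pm1)$. Here $3\nmid\mu'$, so the $3$-part of the left side is $(q-1)_3\ge9$. The $3$-part of the right side is $3$ or $9(q-1)_3$, a contradiction.
\end{proof}

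\subsection{Subfield subgroups}

\begin{lem}\label{lem:notF}
The subgroup $H$ is not of type {\rm(F)}.
\end{lem}

\begin{proof}
Suppose that $H=T\cap\bT_{\sigma_0}$. We first show that $p\mid t+1$.

Assume not, and let $V$ be a Sylow $p$-subgroup of $H$. Then $V$ fixes a line, and $|K|_p=|H|_p$. By Sylow's theorem $N_T(V)$ is transitive on the points fixed by $V$ and on the lines fixed by $V$. So the subhexagon of Lemma~\ref{lem:fix}(a) has constant valencies. Its number of points, $|N_T(V):N_H(V)|$, is therefore divisible by an integer $s'+1\ge2$ that is prime to $p$.

On the other hand, $V$ contains a regular unipotent element. Hence $V$ lies in a unique Borel subgroup $\mathbf B=\mathbf{SU}$ of $\bT$, where $\mathbf U$ is the unipotent radical and $\mathbf S$ is a $\sigma_0$-stable maximal torus. Moreover $V=\mathbf U_{\sigma_0}$ and $C_{\bT}(V)\le\mathbf U$. If $g\in N_T(V)$, then $g\in\mathbf B$ and $g^{-1}g^{\sigma_0}$ centralises $V$. So $g=g_0g_1$ with $g_0\in\mathbf S_{\sigma_0}$ and $g_1\in\mathbf U_\sigma\le T$, and then $g_0\in N_H(V)$. Thus $|N_T(V):N_H(V)|$ is a power of $p$. This contradiction proves that $p\mid t+1$.

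Next suppose that $\bT$ is not $A_1$ or $A_2$. Let $j$ be the dimension of the class of long root elements of $\bT$. Then $j=2h^\vee-2$, where $h^\vee$ is the dual Coxeter number, and so $j\le N$. Over a field of order $q\ge7$, the number of long root elements lies between $\frac56q^j$ and $\frac76q^j$. Applying this to $q$ and $q_0$, we find a long root element $x\in H$ with
\[ \frac{|x^T\cap H|}{|x^T|}\ge\frac57Q^{-j}\ge\frac5{7v_p}.\]
This ratio is the proportion of points fixed by $x$. By Lemmas~\ref{lem:fix}(b) and~\ref{lem:kappa} it is at most $1/(u^2-u+1)\le13/(7\mu)\le13/(21v_p)$, a contradiction.

Thus $\bT=A_l$ with $l\le2$. We claim that $p\nmid|K|$. Otherwise an element $x$ of order $p$ fixes a line, and hence a point, so we may take $x\in H$. Let $f$ be the number of its fixed points. The group $\mathbf C=C_{\bT}(x)$ is connected, so $x$ has $|\mathbf C_\sigma:\mathbf C_{\sigma_0}|$ fixed points on the cosets of $\bT_{\sigma_0}$ in $\bT_\sigma$. Hence $f\le Q^l$ if $x$ is regular, and $f\le2Q^4$ otherwise. Each $C_T(x)$-orbit on the fixed points has length divisible by $Q^l$ or $Q^3$ respectively. So $f\le f_p^2$, contradicting Lemma~\ref{lem:fix}(b). This proves the claim, and it follows that $(t+1)_p=|H|_p=q_0^N$.

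Suppose that $q=q_0^2$. We have $v>s^3t^2\ge t^3\ge(q_0^N-1)^3$. However, $v=\frac12q_0(q_0^2+1)$ if $l=1$, and $v<2q_0^8$ if $l=2$. Both are impossible as $q_0\ge7$.

Therefore $q\ge q_0^3$. Subgroups of type (E) occur in rank at most two and type $A$ only for $q\le p^2$, by \cite[Tables 8.1--8.6]{BHRD}. So the $p'$-group $K$ is the normaliser of a maximal torus $S$ of $T$, with $|S|\ge(q-1)^l/(l+1)$. The stabiliser in $S$ of a point is conjugate to an abelian $p'$-subgroup of $\bT_{\sigma_0}$, and so has order at most $(q_0+1)^l$. Since $S$ permutes the $s+1$ points of a line,
\[ s+1\ge\frac{(q-1)^l}{(l+1)(q_0+1)^l}>\frac14Q^l .\]
But $\eps(v)<1.03\,Q^l$ by \eqref{eq:F}, and $v_p\ge Q>p$. This contradicts Lemma~\ref{lem:kappa}(a).
\end{proof}

\subsection{The remaining subgroups}

By Lemmas~\ref{lem:notR} and~\ref{lem:notF}, the subgroup $H$ is of type (E).

\begin{lem}\label{lem:small}
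The group $\bT$ is $A_1$ or $A_2$, and $p\nmid|H|$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:E}(b) we have $\eps(H)\ge1$. Also $v_p=q^N/|H|_p$ and $\eps(v)<q^l/\eps(H)$. So if $l\ge2$, parts (b) and (c) of Lemma~\ref{lem:kappa} give
\begin{equation}\label{eq:E}
|H|_p>q^{N-4l}\quad\text{and}\quad 32\,q^{N-2l}|H||K|<|H|_p^5 .
\end{equation}

Suppose that $N\ge4l$, so that $l\ge4$. The first inequality and Lemma~\ref{lem:E}(b) give $|H|_p\le p^2$. The second then gives $q^8\le q^{N-2l}<|H|_p^3\le p^6$, a contradiction.

Suppose that $2l\le N<4l$. Then $32|H||K|<|H|_p^5$, so $|H|_p=7$ and $|H|\ge168$ by Lemma~\ref{lem:E}(b). This forces $|K|\le3$, and no such stabiliser appears in \cite[Chapter 8]{BHRD}.

Thus $N<2l$, and $\bT$ is $A_1$ or $A_2$. By \cite[Tables 8.1--8.6]{BHRD}, the group $H$ is $\mathrm A_4$, $\mathrm S_4$ or $\mathrm A_5$ in the first case. In the second it is one of
\begin{equation}\label{eq:four}
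3^2{:}\mathrm Q_8,\qquad 3^2{:}\SL_2(3),\qquad \mathrm A_6,\qquad \PSL_2(7)\ \text{ with } p\ne7.
\end{equation}
In all cases $p\nmid|H|$.
\end{proof}

\begin{lem}\label{lem:A1}
The group $\bT$ is not $A_1$.
\end{lem}

\begin{proof}
Suppose otherwise. Then $\mu=\kappa q$, and $\mu'$ divides $q^2-1$. As $\mu\equiv\pm2u\pmod{\mu'}$, we see that $\mu'$ divides $4u^2-\kappa^2$. The quotient is odd, because $\kappa$ is odd.

Since $|H|\ge12$, we have $\eps(v)<q/24$. So \eqref{eq:eps} gives $\kappa^2<q/50\le\mu/50$, and in particular $u\ge7$. It follows that $3\mu'<4u^2-\kappa^2<5\mu'$. The quotient is therefore $4$, a contradiction.
\end{proof}

\begin{lem}\label{lem:A2}
The group $\bT$ is not $A_2$.
\end{lem}

\begin{proof}
Suppose otherwise. As $v_p=|T|_p$, we have $p\nmid t+1$. So the dual of $\Gamma$ also satisfies Hypothesis~\ref{hyp}, and both $H$ and $K$ are among the groups in \eqref{eq:four}. By \eqref{eq:E}, $q>32|H||K|\ge32\cdot72^2>10^5$.

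Each group in \eqref{eq:four} has between one and three classes of elements of order $4$. Each such element is real and generates its own centraliser. The real elements of order $4$ in $T$ have eigenvalues $1,i,-i$ and form a single class. Let $y$ be one of them. Then $y$ fixes a point and a line, so its fixed elements form a connected graph $\Sigma$ of diameter at most $6$. The centraliser $S=C_T(y)$ is abelian of order at least $(q-1)^2/3$. The quotient $S/\langle y\rangle$ acts semiregularly on the vertices of $\Sigma$, with at most three orbits on points and at most three on lines.

Suppose that a point $\alpha$ of $\Sigma$ lies on three distinct lines $L$, $L^g$, $L^h$ of $\Sigma$, with $g,h\in S$. Since $gh=hg$, the sequence
\[ \alpha,\ L^g,\ \alpha^g,\ L^{gh},\ \alpha^h,\ L^h \]
is a cycle of length $6$, which is impossible. The same argument applies with points and lines interchanged. So every vertex of $\Sigma$ has valency at most $6$, and $\Sigma$ has fewer than $6^6$ vertices. But it has at least $|S|/4\ge(q-1)^2/12>10^8$ vertices, a contradiction.
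\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hex}]
Lemmas~\ref{lem:notR} and~\ref{lem:notF} exclude types (R) and (F), and Lemmas~\ref{lem:small}--\ref{lem:A2} exclude type (E).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A finite thick hexagon with three points on each line is classical by \cite{CT}. So we may assume that $s,t\ge3$ if $m=6$, and then $v,b\ge364$ for both values of $m$. By \cite{BGPPS}, $G$ is almost simple and its socle $T$ is of Lie type. Since $G$ is primitive on points and on lines, $T$ is transitive on both.

If $T$ is ${}^2B_2(q)$, ${}^2G_2(q)$ or ${}^2F_4(q)$ with $q>3$, then $\Gamma$ is a Ree--Tits octagon or its dual by \cite{MP}. We regard ${}^2G_2(3)'$ as $\PSL_2(8)$.

Let $T={}^2F_4(2)'$. By \cite{Atlas}, the degree $n$ of a primitive action of $G$ is $1755$ or $2925$, or else satisfies $n<n_2^3$. So Lemma~\ref{lem:arith} with $p=2$ shows that, up to duality, $v\in\{1755,2925\}$. A hexagon is impossible, as $M\ge91$ would have to divide $39$. Hence $\Gamma$ is an octagon with $\{s,t\}=\{2,4\}$, and we may take $v=1755$. The collinearity graph then has valency $10$. The subdegrees of $T$ are $1$, $10$, $80$, $640$ and $1024$, so this graph is determined and $\Gamma$ is the Ree--Tits octagon.

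In all other cases $T$ is as in Section~\ref{sec:prelim}. Suppose that neither the point-stabiliser nor the line-stabiliser in $T$ is parabolic. Then Theorem~\ref{thm:index} excludes Lemma~\ref{lem:arith}(i) for both $\Gamma$ and its dual. So one of these satisfies Hypothesis~\ref{hyp}, contradicting Proposition~\ref{prop:hex}. Thus one of the two stabilisers is parabolic, and the result follows from Proposition~\ref{prop:parabolic} applied to $\Gamma$ or its dual.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} S. H. Alavi and T. C. Burness, \emph{Large subgroups of simple groups}, J. Algebra \textbf{421} (2015), 187--233.

\bibitem{BGPPS} J. Bamberg, S. P. Glasby, T. Popiel, C. E. Praeger and C. Schneider, \emph{Point-primitive generalised hexagons and octagons}, J. Combin. Theory Ser. A \textbf{147} (2017), 186--204.

\bibitem{BHRD} J. N. Bray, D. F. Holt and C. M. Roney-Dougal, \emph{The maximal subgroups of the low-dimensional finite classical groups}, Cambridge University Press, 2013.

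\bibitem{BvM} F. Buekenhout and H. Van Maldeghem, \emph{Finite distance-transitive generalized polygons}, Geom. Dedicata \textbf{52} (1994), 41--51.

\bibitem{BFL} T. C. Burness, T. Feng and J. Lu, \emph{Primitive flag-transitive generalized quadrangles}, arXiv:2610.38819.

\bibitem{Ca} R. W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem{CT} A. M. Cohen and J. Tits, \emph{On generalized hexagons and a near octagon whose lines have three points}, European J. Combin. \textbf{6} (1985), 13--27.

\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

\bibitem{Cr} D. A. Craven, \emph{The maximal subgroups of $F_4(q)$, $E_6(q)$, and ${}^2E_6(q)$ and related almost simple groups}, Invent. Math. \textbf{234} (2023), 637--719.

\bibitem{CST} D. A. Craven, D. I. Stewart and A. R. Thomas, \emph{A new maximal subgroup of $E_8$ in characteristic $3$}, Proc. Amer. Math. Soc. \textbf{150} (2022), 1435--1448.

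\bibitem{FH} W. Feit and G. Higman, \emph{The nonexistence of certain generalized polygons}, J. Algebra \textbf{1} (1964), 114--131.

\bibitem{GK} M. Giudici and C. S. H. King, \emph{On edge-primitive $3$-arc-transitive graphs}, J. Combin. Theory Ser. B \textbf{151} (2021), 282--306.

\bibitem{GPP} S. P. Glasby, E. Pierro and C. E. Praeger, \emph{Point-primitive generalised hexagons and octagons and projective linear groups}, Ars Math. Contemp. \textbf{21} (2021).

\bibitem{Ka} W. M. Kantor, \emph{Primitive permutation groups of odd degree, and an application to finite projective planes}, J. Algebra \textbf{106} (1987), 15--45.

\bibitem{KL} P. B. Kleidman and M. W. Liebeck, \emph{The subgroup structure of the finite classical groups}, Cambridge University Press, 1990.

\bibitem{LSS} M. W. Liebeck, J. Saxl and G. M. Seitz, \emph{Subgroups of maximal rank in finite exceptional groups of Lie type}, Proc. London Math. Soc. \textbf{65} (1992), 297--325.

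\bibitem{LSe} M. W. Liebeck and G. M. Seitz, \emph{A survey of maximal subgroups of exceptional groups of Lie type}, Groups, combinatorics and geometry (Durham, 2001), World Scientific, 2003, 139--146.

\bibitem{Lj} W. Ljunggren, \emph{Noen setninger om ubestemte likninger av formen $(x^n-1)/(x-1)=y^q$}, Norsk Mat. Tidsskr. \textbf{25} (1943), 17--20.

\bibitem{MP} L. Morgan and T. Popiel, \emph{Generalised polygons admitting a point-primitive almost simple group of Suzuki or Ree type}, Electron. J. Combin. \textbf{23} (2016), Paper 1.34.

\bibitem{SvM} C. Schneider and H. Van Maldeghem, \emph{Primitive flag-transitive generalized hexagons and octagons}, J. Combin. Theory Ser. A \textbf{115} (2008), 1436--1455.

\bibitem{Sc} A. K. Schr\"oder, \emph{The maximal subgroups of the classical groups in dimension $13$, $14$ and $15$}, PhD thesis, University of St Andrews, 2015.

\bibitem{Th} J. A. Thas, \emph{A restriction on the parameters of a subhexagon}, J. Combin. Theory Ser. A \textbf{21} (1976), 115--117.

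\bibitem{vM} H. Van Maldeghem, \emph{Generalized polygons}, Birkh\"auser, 1998.

\bibitem{Ze} V. I. Zenkov, \emph{Intersections of nilpotent subgroups in finite groups}, Fundam. Prikl. Mat. \textbf{2} (1996), 1--92.

\end{thebibliography}

\end{document}
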